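\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}

\newcommand{\deft}[1]{\textbf{#1}}
\newcommand{\lam}{\lambda}
\newcommand{\lj}{\lambda{\tt j}}
\newcommand{\unf}{{\tt j}}
\newcommand{\fv}[1]{{\tt fv}(#1)}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\num}[1]{\overline{#1}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\wh}{\rightarrow_{\tt wh}}
\newcommand{\whp}{\rightarrow^{+}_{\tt wh}}
\newcommand{\eqb}{=_{\beta}}
\newcommand{\eqbe}{=_{\beta\eta}}
\newcommand{\eqj}{=_{\lambda{\tt j}}}
\newcommand{\tI}{{\tt I}}
\newcommand{\tK}{{\tt K}}
\newcommand{\tF}{{\tt F}}
\newcommand{\tP}{{\tt P}}
\newcommand{\tE}{{\tt E}}
\newcommand{\tG}{{\tt G}}
\newcommand{\tO}{{\tt O}}
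\newcommand{\tR}{{\tt R}}
\newcommand{\suc}{{\tt succ}}
\newcommand{\eq}{{\tt eq}}
\newcommand{\chk}{{\tt chk}}
\newcommand{\lp}{{\tt loop}}
\newcommand{\run}{{\tt run}}
\newcommand{\seq}{{\tt seq}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\Ap}{{\sf Ap}}
\newcommand{\Lam}{{\sf Lam}}
\newcommand{\Th}{{\sf Th}}
\newcommand{\Tot}{{\sf Tot}}
\newcommand{\HH}{\mathcal{H}}

\title{Incompleteness of finitary models\\ for the (structural) $\lambda$-calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a denotational model can validate exactly the rules and permutations of the structural $\lam$-calculus $\lj$. On $\lam$-terms this is the problem of Honsell and Ronchi Della Rocca. First, we construct a closed term that denotes the least closed term in every \emph{finitary} model. This class contains all reflexive Scott domains, all countably based reflexive domains, and all reflexive objects of the stable, strongly stable, relational and probabilistic coherence semantics. Second, we deduce that one explicit equation, unprovable in $\lam\beta\eta$, holds in all these models, and that the equational theory of each of them is $\Pi^0_2$-hard. For these classes, this answers the problem negatively and proves the conjecture of Berline, Manzonetto and Salibra that the theory is never recursively enumerable. Finally, we show that in an \emph{arbitrary} reflexive cpo the least fixed point operator is $\lam$-definable from $\bot$, and conclude that no reflexive cpo has the theory $\HH$. The case of $\lam\beta$ and $\lam\beta\eta$ for arbitrary reflexive cpos is not settled.
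\end{abstract}

\section*{Introduction}

Linear Logic~\cite{Girard87} came out of the analysis of a denotational model, and its syntax has been measured against models ever since. Proof-Nets identify proofs that differ by inessential permutations. Injectivity theorems confirm that nothing more should be identified: the relational model separates the cut-free nets of multiplicative exponential Linear Logic~\cite{deCarvalho16}.

In the untyped setting nets need not have a normal form, and the corresponding question is one of \emph{completeness}. Is there a model in which two programs have the same value only when the syntax proves them equal?\medskip

\deft{The structural $\lam$-calculus and its equations}. Accattoli and Kesner~\cite{AK12} study a term syntax $\lj$ for untyped Proof-Nets. Its explicit substitutions, called \emph{jumps}, are erased, used or duplicated by weakening, dereliction and contraction. They add increasingly large families of permutation equations to it, and prove that strong normalisation is preserved. All these equations are sound in the usual models. It is natural to ask whether the list is complete for one of them, or can be completed by further axioms.

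Two $\lj$-terms are provably equal exactly when their unfoldings are $\beta$-convertible. The question is therefore a well-known one about the $\lam$-calculus, which comes in three forms.
\begin{enumerate}[(Q1)]
\item Is $\lam\beta$ or $\lam\beta\eta$ the theory of a reflexive cpo? This was asked by Honsell and Ronchi Della Rocca~\cite{HR92}, and is Problem 22 of the TLCA list.
\item Can the theory of a continuous, stable or strongly stable model be recursively enumerable (r.e.) at all? Berline, Manzonetto and Salibra~\cite{BMS09} conjecture that it cannot.
\item Can it be the theory $\HH$, generated by equating all unsolvable terms? This question has been studied in particular for graph models~\cite{Berline06,BS08}.
\end{enumerate}

\deft{Content of the paper}. We call a model \emph{finitary} when its identity is a directed supremum of elements that cannot keep infinitely many points apart. No effectivity or extensionality is assumed. The class includes every reflexive Scott domain or continuous lattice, every countably based reflexive domain, and every reflexive object built from dI-domains, coherence spaces, hypercoherences, relations or probabilistic coherence spaces. Models are always non-trivial, and a \emph{combinator} is a closed $\lam$-term.

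\begin{main}
There are combinators $\BB$ and $\YY$ with the following properties. Let $A$ be a finitary model, or a reflexive cpo with continuous binary meets, or a reflexive cpo equating all unsolvable combinators. Then:
\begin{enumerate}[\rm(1)]
\item $\BB$ denotes the least combinator of $A$, and $\YY f$ denotes $\sup_n f^n\BB$ for every combinator $f$.
\item $A$ equates $\BB\,(\lam x.x)$ and $\BB\,(\lam xy.x)$, which are not $\beta\eta$-convertible.
\item The equational theory of $A$ is $\Pi^0_2$-hard.
\end{enumerate}
\end{main}

This answers (Q1) and (Q2) negatively for all the classes just listed, and (Q3) negatively for these and for all reflexive cpos. The bound in (3) is optimal, since Scott's $D_\infty$ has a $\Pi^0_2$ theory. We do not settle (Q1) and (Q2) for the remaining reflexive cpos.

The proof exploits contraction. The term $\BB$ counts $0,1,2,\ldots$ forever. At round $k$ it duplicates its counter and compares the two copies. If they differed, it would stop counting and become the $k$-th combinator. Under reduction they never differ. In a finitary model, however, the identity wire carrying the second copy is a supremum of approximations, each of which confuses almost every numeral with another one. Every approximation of $\BB$ is thus below every combinator, and so is $\BB$.\medskip

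\deft{Road Map}.
\begin{enumerate}[$\bullet$]
\item Section~\ref{s:prelim} fixes notation for orders and $\lam$-terms.
\item Section~\ref{s:models} presents $\lj$ and its models, and shows that the usual models are finitary.
\item Section~\ref{s:loop} constructs $\BB$ and $\YY$, and reduces point (1) to an approximation property.
\item Section~\ref{s:classes} establishes point (1) for the three classes of models.
\item Section~\ref{s:theory} derives points (2) and (3).
\item Section~\ref{s:cons} draws the consequences, including the answers to (Q1)--(Q3).
\end{enumerate}

\deft{Related Work}. It has long been known that \emph{some} $\lam$-theories are not theories of continuous models~\cite{HR92,Salibra03}. Completeness can be obtained by changing the notion of model: Di Gianantonio, Honsell and Plotkin~\cite{DHP95} weaken continuity to $\omega_1$-continuity, and Honsell and Plotkin~\cite{HP09} do not require all continuous functions to be representable.

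Selinger~\cite{Selinger03} proves that the combinators form an antichain in any ordered model whose theory is $\lam\beta$ or $\lam\beta\eta$. The idea of attacking (Q1) by finding two comparable combinators comes from there. Bucciarelli and Salibra~\cite{BS08} carry it out for graph models.

The closest results are those of~\cite{BMS09} and~\cite{CS09}. The first shows that an \emph{effective} model has neither $\lam\beta$ nor $\lam\beta\eta$ as its theory, and that its inequational theory is not r.e. It also shows that the equational theory of an effective stable or strongly stable model is not r.e. Terms lying below several given terms already appear there, obtained by recursion theory. Carraro and Salibra~\cite{CS09} use effective information systems to treat $\lam\beta\eta$ and inequational theories for extensional reflexive Scott domains. We do not claim these cases of (Q1) and (Q2) as new. Our contributions are the combinators $\BB$ and $\YY$, which work uniformly in all the models, the lower bound on \emph{equational} theories without effectivity assumptions, and the results on arbitrary reflexive cpos.

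Park~\cite{Park76} showed that Curry's fixed point combinator need not denote the least fixed point operator. Theorem~\ref{t:lfp} shows that another term, with $\bot$ as a parameter, always does. The pigeonhole step of our proof is the pumping argument familiar from automata theory.

\section{Preliminary notions}
\label{s:prelim}

A \deft{dcpo} is a poset in which every (non-empty) directed subset has a supremum. A \deft{cpo} is a dcpo with a least element $\bot$. A map is \deft{continuous} if it preserves directed suprema, and $[X\to Y]$ is the dcpo of continuous maps, ordered pointwise. A subset is \deft{closed} if it is downward closed and closed under directed suprema. If $g$ is continuous, every set $\{x\mid g(x)\le b\}$ is closed. We refer to~\cite{AJ94} for domain theory.

\begin{lem}[Gluing]
\label{l:glue}
Let $g,h\in[X\to Y]$ with $g\le h$, and let $C\subseteq X$ be closed. The map equal to $g$ on $C$ and to $h$ outside $C$ is continuous.
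\end{lem}

\begin{proof}
The map is monotone, because $C$ is downward closed and $g\le h$. Let $S$ be directed. If $\sup S\in C$, then $S\subseteq C$ and we use the continuity of $g$. Otherwise some $s\in S$ is outside $C$. The elements of $S$ above $s$ are cofinal in $S$ and outside $C$, so we use the continuity of $h$.
\end{proof}

For the $\lam$-calculus we follow~\cite{Barendregt84}. We write $t\{x/u\}$ for substitution and $f^nt$ for $f(f(\cdots(f\,t)))$ with $n$ occurrences of $f$. We set
\[
\tI:=\lam x.x,\qquad \tK:=\lam xy.x,\qquad \tF:=\lam xy.y,\qquad \tP:=\lam xyp.p\,x\,y,\qquad \Omega:=(\lam x.xx)(\lam x.xx).
\]
\deft{Weak head reduction} is given by $(\lam x.t)\,u\,v_1\ldots v_n\wh t\{x/u\}\,v_1\ldots v_n$, where $n\ge0$. Thus $t\wh t'$ implies $t\,v\wh t'v$. Turing's combinator $\Theta$ satisfies $\Theta\,t\whp t\,(\Theta\,t)$. If $t$ has an infinite weak head reduction, then $t$ and $\lam x.t$ are unsolvable and, by standardisation, $t$ does not $\beta$-reduce to an abstraction.

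\begin{lem}
\label{l:zero}
Let $t$ have an infinite weak head reduction, and let $u,v$ be distinct $\beta\eta$-normal forms. Then $t\,u\neq_{\beta\eta}t\,v$.
\end{lem}

\begin{proof}
Suppose that $t$ $\beta\eta$-reduces to an abstraction. By postponement of $\eta$, some $\beta$-reduct of $t$ $\eta$-reduces to an abstraction. That reduct must itself be an abstraction, which is impossible. Hence all reducts of $t\,u$ have the form $t'u$, and all reducts of $t\,v$ have the form $t''v$. We conclude by confluence.
\end{proof}

We use the \deft{numerals} $\num0:=\tK$ and $\num{k+1}:=\suc\,\num k$, where $\suc:=\lam nxy.y\,n$. They satisfy
\begin{equation}
\label{e:num}
\num0\,u\,v\whp u,\qquad\qquad \num{k+1}\,u\,v\whp v\,\num k .
\end{equation}
All recursive functions and predicates are $\lam$-definable on them~\cite[Section 6.4]{Barendregt84}. By a theorem of Kleene~\cite[Section 8.1]{Barendregt84}, there is a combinator $\tE$ such that $\tE\,\num k\eqb u$ whenever $k$ is the G\"odel number of a combinator $u$. The terms $\tI^nu$ have distinct G\"odel numbers, so
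\begin{equation}
\label{e:enum}
\text{for every combinator $u$ there are infinitely many $k$ with } \tE\,\num k\eqb u .
\end{equation}

We identify a $\lam$-theory with its set of equations between combinators. The theories $\lam\beta$ and $\lam\beta\eta$ are r.e. The theory $\HH$ is generated by the equations between unsolvable terms, and $\HH\eta$ by these and $\eta$. Unsolvability is co-r.e.\ and derivations are finite, so $\HH$ and $\HH\eta$ are $\Sigma^0_2$.

The set $\Tot$ of indices of Turing machines that halt on every input is $\Pi^0_2$-complete. A set is \deft{$\Pi^0_2$-hard} if $\Tot$ many-one reduces to it. Such a set is not $\Sigma^0_2$, and in particular not r.e.

\section{The structural $\lj$-calculus and its models}
\label{s:models}

\subsection{Jumps and equations}

We recall the calculus of~\cite{AK12}. Its terms are
\[
t,u::=x\mid\lam x.t\mid t\,u\mid t[x/u],
\]
where the \deft{jump} $[x/u]$ binds $x$ in $t$. Figure~\ref{f:lj} gives its rules and equations. There $|t|_x$ counts the free occurrences of $x$ in $t$, and ${\tt L}$ is a list of jumps binding no free variable of $u$. The term $t_{[y]_x}$ results from renaming some, but not all, free occurrences of $x$ to a fresh $y$. We write $\eqj$ for the congruence generated by the whole figure.

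\begin{figure}[ht]
\[
\begin{array}{rlll}
(\lam x.t){\tt L}\;u & \mapsto_{\tt dB} & t[x/u]{\tt L}\\
t[x/u] & \mapsto_{\tt w} & t & \text{if }|t|_x=0\\
t[x/u] & \mapsto_{\tt d} & t\{x/u\} & \text{if }|t|_x=1\\
t[x/u] & \mapsto_{\tt c} & t_{[y]_x}[x/u][y/u] & \text{if }|t|_x>1\\[6pt]
t[x/u][y/v] & \sim & t[y/v][x/u] & \text{if }x\notin\fv v,\ y\notin\fv u\\
\lam y.(t[x/u]) & \sim & (\lam y.t)[x/u] & \text{if }y\notin\fv u\\
t[x/u]\,v & \sim & (t\,v)[x/u] & \text{if }x\notin\fv v\\
(t\,v)[x/u] & \sim & t\,(v[x/u]) & \text{if }x\notin\fv t,\ x\in\fv v\\
t[y/v][x/u] & \sim & t[y/v[x/u]] & \text{if }x\notin\fv t,\ x\in\fv v
\end{array}
\]
\caption{The $\lj$-calculus modulo permutations}
\label{f:lj}
\end{figure}

The \deft{unfolding} $\unf(t)$ is the $\lam$-term defined by $\unf(t[x/u]):=\unf(t)\{x/\unf(u)\}$, and homomorphically on the other constructors.

\begin{lem}[Unfolding]
\label{l:unfold}
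$t\eqj u$ if and only if $\unf(t)\eqb\unf(u)$.
\end{lem}

\begin{proof}
By induction on $t$ we have $\fv{\unf(t)}\subseteq\fv t$ and $\unf(t\{x/u\})=\unf(t)\{x/\unf(u)\}$. Hence $\unf$ maps the two sides of ${\tt dB}$ to the two sides of a $\beta$-step, and the two sides of every other line of Figure~\ref{f:lj} to the same term. Since $\eqb$ is a congruence compatible with substitution, this gives one direction.

Conversely, $t[x/u]$ reduces to $t\{x/u\}$, by induction on $|t|_x$ (full composition~\cite{AK12}). Thus $t\eqj\unf(t)$, and $\eqj$ contains $\eqb$.
\end{proof}

Accordingly, the value of a $\lj$-term in a model is the value of its unfolding, and we can state all results for $\lam$-terms.

\subsection{Models}

We need very little structure. A \deft{model} is a dcpo $A$ with at least two elements, a continuous operation $\cdot:A\times A\to A$, and a value $\sem t\in A$ for every closed $\lam$-term $t$ with constants in $A$, such that
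\[
\sem a=a,\qquad\quad \sem{t\,u}=\sem t\cdot\sem u,\qquad\quad t\eqb u\ \text{ implies }\ \sem t=\sem u .
\]
When $A$ is fixed we let closed terms stand for their values. We write $t\le u$ for $\sem t\le\sem u$, and $t\approx u$ for $\sem t=\sem u$. The word \deft{combinator} is reserved for closed terms \emph{without} constants. The \deft{theory} $\Th(A)$ is the set of equations between combinators that hold in $A$. The model is \deft{sensible} if all unsolvable combinators have the same value. Note that $\tK\not\approx\tF$, since otherwise $a\approx\tK\,a\,b\approx\tF\,a\,b\approx b$ for all $a,b\in A$.

A \deft{reflexive cpo} is a cpo $D$ with at least two elements, together with continuous maps $\Ap:D\to[D\to D]$ and $\Lam:[D\to D]\to D$ such that $\Ap\circ\Lam$ is the identity. It is a model~\cite[Section 5.4]{Barendregt84}, with
\[
a\cdot b:=\Ap(a)(b),\qquad\qquad \sem{\lam x.t}:=\Lam\bigl(a\mapsto\sem{t\{x/a\}}\bigr).
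\]

More generally, consider a cartesian closed category whose hom-sets are dcpos, with continuous composition, pairing and currying. Let $U$ be a \deft{reflexive object}, that is, an object having $U^U$ as a retract. If $U$ has at least two points $1\to U$, they form a model~\cite[Section 5.5]{Barendregt84}. The category need not have enough points. Every $\pi:U\to U$ has a \deft{name} $\hat\pi$, the point obtained by currying $\pi$ and embedding $U^U$ in $U$. The map $\pi\mapsto\hat\pi$ is continuous, and
\begin{equation}
\label{e:name}
\hat\pi\cdot a=\pi\circ a,\qquad\qquad \widehat{{\rm id}}=\sem\tI .
\end{equation}

\subsection{Finitary models}

An element $d$ of a model $A$ is \deft{narrow} if for every sequence $(a_k)_{k\in\nat}$ in $A$ there are $k\neq m$ with $d\,a_k\le a_m$. The model is \deft{finitary} if $\sem\tI$ is the supremum of a directed set of narrow elements.

Recall that an \deft{FS-domain} is a cpo $D$ whose identity is a directed supremum of continuous maps $\pi$ with the following property: there is a finite $M\subseteq D$ such that every $a\in D$ satisfies $\pi(a)\le b\le a$ for some $b\in M$. Scott domains, continuous lattices and bifinite domains, of any cardinality, are FS-domains~\cite[Section 4.2]{AJ94}.

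\begin{prop}
\label{p:examples}
The following models are finitary.
\begin{enumerate}[\rm(1)]
\item Reflexive cpos that are FS-domains.
\item Reflexive cpos that are continuous and have a countable basis.
\item Reflexive objects of the stable semantics (dI-domains, coherence spaces), of the strongly stable semantics (dI-domains with coherence, hypercoherences), and of the relational semantics.
\item Reflexive objects of the semantics of probabilistic coherence spaces.
\end{enumerate}
\end{prop}

\begin{proof}
By~\eqref{e:name} it suffices to write the identity as a directed supremum of morphisms $\pi$ such that every sequence of points has $k\ne m$ with $\pi\circ a_k\le a_m$.
\begin{enumerate}[(1)]
\item Take the maps $\pi$ of the definition. Two indices $k\neq m$ use the same $b\in M$, and then $\pi(a_k)\le b\le a_m$.

\item We use Jung's classification~\cite{Jung90},~\cite[Section 4.3]{AJ94}: every cartesian closed full subcategory of the countably based continuous cpos consists of FS-domains. Let $D$ be our model. Both $[D\to D]$ and $D\times D$ are retracts of $D$, the latter through $(a,b)\mapsto\tP\,a\,b$ and $c\mapsto(c\,\tK,c\,\tF)$. So the retracts of $D$ are closed under finite products and function spaces. They are all continuous and countably based. Hence $D$ is an FS-domain.

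\item In these categories~\cite{Berry78,Girard87,BE91,Ehrhard93,BEM07} a point is a set of tokens. For a dI-domain the tokens are the primes, with their order; in the other cases they are the elements of the web, discretely ordered. Each finite downward closed set $X$ of tokens gives a morphism $\pi_X$, obtained by restricting the trace of the identity to $X$. It acts on points by $a\mapsto a\cap X$. The $\pi_X$ are directed and their supremum is the identity. Since $X$ is finite, there are $k\neq m$ with $a_k\cap X=a_m\cap X\subseteq a_m$.

\item Here points are vectors of non-negative reals indexed by the web, and each coordinate is bounded over all points~\cite{DE11}. For a finite set $X$ of coordinates and $0<\varepsilon<1$, let $\pi$ be $1-\varepsilon$ times the projection on $X$. These morphisms are directed, with the identity as supremum. Given a sequence of points, pass to a subsequence on which every coordinate in $X$ converges, and those with limit $0$ are non-increasing. Then $\pi\circ a_k\le a_m$ whenever $m$ is large and $k>m$.\qedhere
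\end{enumerate}
\end{proof}

\section{A loop that checks its own contractions}
\label{s:loop}

\subsection{The terms}

Figure~\ref{f:terms} contains the whole construction. The combinator $\lp$ unfolds a function $f$ forever, passing through a test $t$ at every round. The test $\chk\,z$ compares the counter with itself. It continues with $r$ if the comparison succeeds, and leaves to $z\,a$ otherwise.

\begin{figure}[ht]
\[
\begin{array}{rcl}
\eq & := & \Theta\,\bigl(\lam e\,a\,b.\ a\ (b\ \tK\ (\lam b'.\tF))\ (\lam a'.\ b\ \tF\ (\lam b'.\,e\,a'\,b'))\bigr)\\[2pt]
\lp & := & \Theta\,\bigl(\lam l\,t\,f\,a.\ t\ a\ (f\,(l\,t\,f\,(\suc\,a)))\bigr)\\[2pt]
\chk & := & \lam z\,a\,r.\ \eq\ a\ a\ r\ (z\,a)\\[2pt]
\run & := & \lam z\,f.\ \lp\,(\chk\,z)\,f\,\num0\\[6pt]
\BB & := & \run\ \tE\ \tI\\[2pt]
\YY & := & \run\ \BB
\end{array}
\]
\caption{The combinators $\BB$ and $\YY$}
\label{f:terms}
\end{figure}

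In $\lj$ the two arguments of $\eq$ come from one contraction step:
\[
(\eq\ a\ a\ r\ (z\,a))[a/\num k]\ \mapsto_{\tt c}\ (\eq\ a\ b\ r\ (z\,a))[a/\num k][b/\num k].
\]
So the comparison always succeeds, and $z$ is never used.

\begin{lem}
\label{l:reductions}
For all terms $t,f,z,r$ and all $k,m,n\in\nat$:
\begin{enumerate}[\rm(1)]
\item\label{r:eq} $\eq\,\num k\,\num m\whp\tK$ if $k=m$, and $\eq\,\num k\,\num m\whp\tF$ if $k\neq m$.
\item\label{r:loop} $\lp\,t\,f\,\num k\whp t\,\num k\,(f\,(\lp\,t\,f\,\num{k+1}))$.
\item\label{r:chk} $\chk\,z\,\num k\,r\whp r$.
\item\label{r:run} $\run\,z\,f\eqb f^n(\lp\,(\chk\,z)\,f\,\num n)$.
\item\label{r:inf} $\run\,z\,\tI$ has an infinite weak head reduction.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{e:num}, the term $\eq\,\num k\,\num m$ weak head reduces to $\tK$ if $k=m=0$, to $\tF$ if exactly one of $k,m$ is $0$, and to $\eq\,\num{k-1}\,\num{m-1}$ otherwise. Point~\ref{r:eq} follows by induction on $k$. Point~\ref{r:loop} is one unfolding of $\Theta$. For Point~\ref{r:chk},
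\[
\chk\,z\,\num k\,r\whp\eq\,\num k\,\num k\,r\,(z\,\num k)\whp\tK\,r\,(z\,\num k)\whp r .
\]
Points~\ref{r:loop} and~\ref{r:chk} give $\lp\,(\chk\,z)\,f\,\num k\whp f\,(\lp\,(\chk\,z)\,f\,\num{k+1})$, which implies the last two points.
\end{proof}

\subsection{Exits}

Although reduction never reaches $z$, a model can be forced to take it into account. Fix a model $A$ and $z\in A$. An element $t\in A$ \deft{escapes to $z$} if, for all but finitely many $k$,
\[
t\,\num k\,r\le z\,\num k\qquad\text{for every }r\in A .
\]
We say that $z$ is an \deft{exit} of $A$ if $\chk\,z$ is the supremum of a directed set of elements that escape to $z$. The finite set of exceptions may depend on the element.

\begin{lem}[Exit Lemma]
\label{l:exit}
Let $z$ be an exit of $A$ and let $f,b\in A$. If $f^k(z\,\num k)\le b$ for infinitely many $k$, then $\run\,z\,f\le b$.
\end{lem}

\begin{proof}
Write $\chk\,z\approx\sup T$, where $T$ is directed and its elements escape to $z$. By continuity of application,
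\[
\run\,z\,f\approx\lp\,(\chk\,z)\,f\,\num0\approx\sup_{t\in T}\ \lp\,t\,f\,\num0 .
\]
Fix $t\in T$ and put $l_k:=\lp\,t\,f\,\num k$. It suffices to prove $l_0\le b$. Since $t\le\chk\,z$, Lemma~\ref{l:reductions}:\ref{r:loop}--\ref{r:chk} gives, for every $k$,
\[
l_k\approx t\,\num k\,(f\,l_{k+1})\le\chk\,z\,\num k\,(f\,l_{k+1})\approx f\,l_{k+1}.
\]
Hence $l_0\le f^kl_k$ for every $k$. Since $t$ escapes to $z$, we can choose $k$ such that both $f^k(z\,\num k)\le b$ and $t\,\num k\,r\le z\,\num k$ for all $r$. For this $k$ we have $l_k\le z\,\num k$, so
\[
l_0\le f^kl_k\le f^k(z\,\num k)\le b.\qedhere
\]
\end{proof}

A model is \deft{grounded} if it satisfies the following two properties.
\begin{enumerate}
\item[\bf(G1)] $\BB\le u$ for every combinator $u$.
\item[\bf(G2)] $\YY f\approx\sup_n f^n\BB$ for every combinator $f$.
\end{enumerate}
Property {\bf (G1)} gives $\BB\le f\,\BB$, so the sequence in {\bf (G2)} is increasing.

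\begin{lem}[Absorption]
\label{l:absorb}
If {\bf (G1)} holds, then $\BB\,u\approx\BB$ for every combinator $u$, and $\BB\not\approx\tI$.
\end{lem}

\begin{proof}
Both $\BB\,u$ and $\tK\,\BB$ are combinators, so $\BB\le\BB\,u\le\tK\,\BB\,u\approx\BB$. If $\BB\approx\tI$, then $\tK\approx\BB\,\tK\approx\BB\,\tF\approx\tF$, which is impossible.
\end{proof}

\begin{thm}[Sufficient conditions]
\label{t:suff}
Let $A$ be a model.
\begin{enumerate}[\rm(1)]
\item\label{s:one} If $\tE$ is an exit, then {\bf (G1)} holds.
\item\label{s:two} If {\bf (G1)} holds and $\BB$ is an exit, then {\bf (G2)} holds.
\end{enumerate}
\end{thm}

\begin{proof}\hfill
\begin{enumerate}[(1)]
\item Let $u$ be a combinator. By~\eqref{e:enum}, $\tI^k(\tE\,\num k)\approx u$ for infinitely many $k$. The Exit Lemma gives $\BB=\run\,\tE\,\tI\le u$.
\item Let $f$ be a combinator and $b:=\sup_nf^n\BB$. By Lemma~\ref{l:absorb}, $f^k(\BB\,\num k)\approx f^k\BB\le b$ for every $k$. The Exit Lemma gives $\YY f\le b$. Conversely, by Lemma~\ref{l:reductions}:\ref{r:run}, for each $n$ there is a combinator $w$ with $\YY f\eqb f^nw$. By {\bf (G1)}, $f^n\BB\le f^nw$. Hence $b\le\YY f$.\qedhere
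\end{enumerate}
\end{proof}

\section{Three classes of grounded models}
\label{s:classes}

It remains to find exits. We do so in two ways. In a finitary model we approximate one of the two copies of the counter. In a reflexive cpo we lower the test on a closed set containing the large numerals.

\subsection{Finitary models}

\begin{thm}
\label{t:finitary}
Every element of a finitary model is an exit. Hence every finitary model is grounded.
\end{thm}

\begin{proof}
Let $\tI\approx\sup\Delta$, where $\Delta$ is a directed set of narrow elements, and let $z\in A$. Consider
\[
\chk':=\lam d\,z\,a\,r.\ \eq\ a\ (d\,a)\ r\ (z\,a).
\]
Since $\chk'\,\tI\eqb\chk$, the element $\chk\,z$ is the directed supremum of the $t_d:=\chk'\,d\,z$, for $d\in\Delta$. We show that each $t_d$ escapes to $z$.

Call $k$ \emph{confused} if $d\,\num k\le\num m$ for some $m\neq k$. All but finitely many $k$ are confused. Otherwise, the numerals of infinitely many unconfused integers would form a sequence contradicting the narrowness of $d$. If $k$ is confused with $m$, then for every $r$
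\[
t_d\,\num k\,r\ \approx\ \eq\,\num k\,(d\,\num k)\,r\,(z\,\num k)\ \le\ \eq\,\num k\,\num m\,r\,(z\,\num k)\ \approx\ z\,\num k ,
\]
by Lemma~\ref{l:reductions}:\ref{r:eq}. So $z$ is an exit, and Theorem~\ref{t:suff} applies.
\end{proof}

\subsection{Reflexive cpos}

In this subsection $D$ is any reflexive cpo. We do not assume that it has compact elements or a basis. Let $C_n$ be the least closed subset of $D$ containing the values of all $\num k$ with $k\ge n$. Then $C_0\supseteq C_1\supseteq\cdots$, and we put $C_\infty:=\bigcap_nC_n$.

\begin{lem}
\label{l:limit}
If $c\in C_\infty$, then $\eq\,c\,c\,r\,b\le b$ for all $r,b\in D$.
\end{lem}

\begin{proof}
Fix $r$ and $b$. For each $k$, the set $\{y\mid\eq\,\num k\,y\,r\,b\le b\}$ is closed and contains every $\num m$ with $m>k$. It therefore contains $C_{k+1}$, and hence $c$. This shows that the closed set $\{x\mid\eq\,x\,c\,r\,b\le b\}$ contains every numeral. So it contains $C_0$, and hence $c$.
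\end{proof}

\begin{lem}
\label{l:meet}
Let $z\in D$. Suppose that the meet $x\sqcap(z\,a)$ exists for all $x,a\in D$ and is continuous in $(x,a)$. Then $z$ is an exit.
\end{lem}

\begin{proof}
Define continuous maps $g\le h$ from $D\times D$ to $D$ by
\[
h(a,r):=\eq\,a\,a\,r\,(z\,a),\qquad\qquad g(a,r):=h(a,r)\sqcap(z\,a).
\]
Let $h_n$ be equal to $g$ on the closed set $C_n\times D$, and to $h$ elsewhere. Each $h_n$ is continuous by Lemma~\ref{l:glue}, and the sequence increases because the $C_n$ decrease.

Its supremum is $h$. Indeed, if $a\notin C_\infty$, then $h_n(a,r)=h(a,r)$ for large $n$. If $a\in C_\infty$, then $h(a,r)\le z\,a$ by Lemma~\ref{l:limit}, so $g(a,r)=h(a,r)$.

Put $t_n:=\Lam\bigl(a\mapsto\Lam(r\mapsto h_n(a,r))\bigr)$. By continuity of $\Lam$, the $t_n$ increase and
\[
\sup_nt_n=\Lam\bigl(a\mapsto\Lam(r\mapsto h(a,r))\bigr)=\sem{\chk\,z}.
\]
For $k\ge n$ we have $t_n\,\num k\,r\approx g(\num k,r)\le z\,\num k$. So every $t_n$ escapes to $z$.
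\end{proof}

Together with Theorem~\ref{t:suff} this gives the second class.

\begin{cor}
\label{c:meets}
Every reflexive cpo with continuous binary meets is grounded.
\end{cor}

Meets with $\bot$ always exist, so one instance of Lemma~\ref{l:meet} needs no hypothesis at all.

\begin{thm}[Least fixed points]
\label{t:lfp}
In every reflexive cpo $D$, the element $\bot$ is an exit, and
\[
\run\,\bot\,f\approx\sup_nf^n\bot\qquad\text{for every }f\in D .
\]
\end{thm}

\begin{proof}
We have $\bot\,a\le\tK\,\bot\,a\approx\bot$ for every $a$. So $x\sqcap(\bot\,a)$ is constantly $\bot$, and $\bot$ is an exit by Lemma~\ref{l:meet}. The Exit Lemma gives $\run\,\bot\,f\le\sup_nf^n\bot$. The converse inequality follows from Lemma~\ref{l:reductions}:\ref{r:run}.
\end{proof}

Sensibility only says that the unsolvable terms have a common value. The last theorem determines that value.

\begin{thm}
\label{t:sensible}
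In a sensible reflexive cpo every unsolvable combinator denotes $\bot$. Hence every sensible reflexive cpo is grounded.
\end{thm}

\begin{proof}
By Lemma~\ref{l:reductions}:\ref{r:inf} the combinator $\lam z.\run\,z\,\tI$ is unsolvable, so it has the same value as $\lam z.\Omega$. Applying both to $\bot$ and using Theorem~\ref{t:lfp}, we get
\[
\Omega\approx\run\,\bot\,\tI\approx\sup_n\tI^n\bot\approx\bot .
\]
The combinator $\BB$ is also unsolvable, so $\BB\approx\bot$. Thus {\bf (G1)} holds and $\BB$ is an exit. We conclude by Theorem~\ref{t:suff}:\ref{s:two}.
\end{proof}

Theorem~\ref{t:finitary}, Corollary~\ref{c:meets} and Theorem~\ref{t:sensible} prove point (1) of the Main Theorem.

\section{The equational theory of a grounded model}
\label{s:theory}

From now on the only properties of the model that we use are {\bf (G1)} and {\bf (G2)}. The first already gives point (2) of the Main Theorem.

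\begin{thm}[Incompleteness]
\label{t:equation}
Every grounded model satisfies $\BB\,\tI\approx\BB\,\tK$, whereas $\BB\,\tI\neq_{\beta\eta}\BB\,\tK$.
\end{thm}

\begin{proof}
The equation holds by Lemma~\ref{l:absorb}. The terms are not convertible by Lemmas~\ref{l:reductions}:\ref{r:inf} and~\ref{l:zero}.
\end{proof}

One might hope to restore completeness by adding such equations as axioms. Property {\bf (G2)} prevents this, because it allows one equation to express an infinite conjunction. Define
\[
\tG:=\lam s\,h\,a.\ \tP\,(h\,a)\,(s\,h\,(\suc\,a)),\qquad\qquad \seq:=\lam h.\ \YY\,\tG\,h\,\num0 .
\]
The term $\seq\,h$ is the stream of the $h\,\num k$. Syntactically it carries the code of $h$ forever. Its value, however, depends only on the entries of the stream.

\begin{lem}[Infinite conjunctions]
\label{l:conj}
Let $h,h'$ be combinators. In a grounded model, $\seq\,h\approx\seq\,h'$ if and only if $h\,\num k\approx h'\,\num k$ for every $k$.
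\end{lem}

\begin{proof}
For every term $w$, unfolding $\tG$ $n$ times gives
\begin{equation}
\label{e:stream}
(\tG^nw)\,h\,\num0\ \eqb\ \tP\,(h\,\num0)\,\bigl(\tP\,(h\,\num1)\,\bigl(\cdots(\tP\,(h\,\num{n-1})\,(w\,h\,\num n))\cdots\bigr)\bigr).
\end{equation}

Take $w=\BB$. Then $w\,h\,\num n\approx\BB$ by Lemma~\ref{l:absorb}, so the value of~\eqref{e:stream} is determined by the values of $h\,\num0,\ldots,h\,\num{n-1}$. By {\bf (G2)} and continuity, $\seq\,h\approx\sup_n\,(\tG^n\BB)\,h\,\num0$. This proves the implication from right to left.

Conversely, Lemma~\ref{l:reductions}:\ref{r:run} gives $\YY\,\tG\eqb\tG^{k+1}w$ for some $w$. Since $\tP\,u\,v\,\tK\eqb u$ and $\tP\,u\,v\,\tF\eqb v$, we obtain from~\eqref{e:stream}
\[
\seq\,h\ \underbrace{\tF\cdots\tF}_{k}\ \tK\ \eqb\ h\,\num k ,
\]
and likewise for $h'$.
\end{proof}

Next we express a single instance of the halting problem. An arbitrary unsolvable term would not do for divergence, since a model may equate it with $\tI$. We use $\BB$, for which Lemma~\ref{l:absorb} excludes this.

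Let $\tR$ be a combinator such that $\tR\,\num e\,\num k\,\num m$ is $\beta$-convertible to $\tK$ if machine $e$ halts on input $k$ within $m$ steps, and to $\tF$ otherwise. Define
\[
h_e:=\lam a.\ \YY\,\bigl(\lam s\,b.\ \tR\,\num e\,a\,b\ \tI\ (s\,(\suc\,b))\bigr)\,\num0 .
\]

\begin{lem}
\label{l:halt}
In a grounded model, $h_e\,\num k\approx\tI$ if machine $e$ halts on input $k$, and $h_e\,\num k\approx\BB$ otherwise.
\end{lem}

\begin{proof}
We have $h_e\,\num k\eqb\YY\,q\,\num0$, where $q$ is the combinator $\lam s\,b.\ \tR\,\num e\,\num k\,b\ \tI\ (s\,(\suc\,b))$. For every $w$, the term $q\,w\,\num m$ is convertible to $\tI$ if the machine halts within $m$ steps, and to $w\,\num{m+1}$ otherwise. There are two cases.
\begin{enumerate}[$\bullet$]
\item The machine halts. Let $n$ be the least $m$ such that it halts within $m$ steps. By Lemma~\ref{l:reductions}:\ref{r:run}, $\YY q\eqb q^n(q\,w)$ for some $w$. Hence $\YY\,q\,\num0\eqb q\,w\,\num n\eqb\tI$.
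\item The machine does not halt. Then $(q^n\BB)\,\num0\eqb\BB\,\num n\approx\BB$ for every $n$, by Lemma~\ref{l:absorb}. Hence $\YY\,q\,\num0\approx\BB$, by {\bf (G2)} and continuity.\qedhere
\end{enumerate}
\end{proof}

We can now complete the proof of the Main Theorem.

\begin{thm}[$\Pi^0_2$-hardness]
\label{t:hard}
In every grounded model,
\[
\seq\,h_e\approx\seq\,(\tK\,\tI)\qquad\text{if and only if}\qquad e\in\Tot .
\]
Hence the theory of a grounded model is $\Pi^0_2$-hard. So is the set of equations common to any non-empty class of grounded models.
\end{thm}

\begin{proof}
By Lemma~\ref{l:conj}, the equation holds exactly when $h_e\,\num k\approx\tI$ for all $k$. By Lemma~\ref{l:halt} and $\BB\not\approx\tI$, this means that machine $e$ halts on every input. The equation is computable from $e$ and does not depend on the model.
\end{proof}

The bound cannot be raised. Scott's $D_\infty$ is finitary, and its theory $\HH^*$ is $\Pi^0_2$~\cite[Chapters 16 and 19]{Barendregt84}.

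\section{Consequences of the main result}
\label{s:cons}

\subsection{Theories without a model}

We return to the questions of the introduction, starting with (Q1) and (Q2).

\begin{cor}
\label{c:re}
Let $A$ be any of the models of Proposition~\ref{p:examples}, or a reflexive cpo with continuous binary meets. Then $\Th(A)$ is not $\Sigma^0_2$. In particular:
\begin{enumerate}[\rm(1)]
\item $\Th(A)$ is not r.e., and is none of $\lam\beta$, $\lam\beta\eta$, $\HH$, $\HH\eta$.
\item No r.e.\ set of equations, added to Figure~\ref{f:lj}, axiomatises the equality of closed $\lj$-terms in $A$.
\end{enumerate}
\end{cor}

\begin{proof}
The model is grounded by Theorem~\ref{t:finitary} or Corollary~\ref{c:meets}, so Theorem~\ref{t:hard} applies. An axiomatisation as in the second point would make $\Th(A)$ r.e.
\end{proof}

For (Q3) no restriction on the cpo is needed.

\begin{cor}
No reflexive cpo has the theory $\HH$ or $\HH\eta$, or any other $\Sigma^0_2$ theory containing $\HH$.
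\end{cor}

\begin{proof}
Such a model would be sensible. Its theory would be $\Pi^0_2$-hard by Theorems~\ref{t:sensible} and~\ref{t:hard}.
\end{proof}

The same is true of (Q2) once the language has a name for the least element.

\begin{cor}
\label{c:bot}
For every reflexive cpo, the set of valid equations between closed terms with the single constant $\bot$ is $\Pi^0_2$-hard. If some combinator denotes $\bot$, then the theory itself is $\Pi^0_2$-hard.
\end{cor}

\begin{proof}
Replace $\BB$ by $\bot$ and $\YY$ by $\run\,\bot$, and allow $\bot$ to occur in combinators. Then {\bf (G1)} is trivial and {\bf (G2)} is Theorem~\ref{t:lfp}. The proofs of Lemmas~\ref{l:absorb},~\ref{l:conj},~\ref{l:halt} and Theorem~\ref{t:hard} apply unchanged. For the last claim, replace the constant by a combinator denoting it.
\end{proof}

\subsection{Reasoning about fixed points}

Properties {\bf (G1)} and {\bf (G2)} make fixed point induction available for combinators, even in models where the usual fixed point combinators are not least. As an example, let $\tO:=\lam yf.f\,(y\,f)$. A \emph{double fixed point combinator} is a solution of $\tO\,y=y=y\,\tO$. Statman conjectured that there is none up to $\beta$-conversion (see~\cite{Polonsky20}). One term is a solution in all grounded models.

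\begin{prop}
In every grounded model:
\begin{enumerate}[\rm(1)]
\item For all combinators $f$ and $u$, we have $f\,(\YY f)\approx\YY f$, and $f\,u\le u$ implies $\YY f\le u$.
\item The combinator $y:=\YY\,\tO$ satisfies $\tO\,y\approx y\approx y\,\tO$.
\end{enumerate}
\end{prop}

\begin{proof}
The first equation follows from {\bf (G2)} by continuity. If $f\,u\le u$, then $\BB\le u$ gives $f^n\BB\le u$ for all $n$, so $\YY f\le u$. For the second point it remains to compute $y\,\tO$. By induction on $n$, $(\tO^n\BB)\,\tO\eqb\tO^n(\BB\,\tO)$. By Lemma~\ref{l:absorb} this has the same value as $\tO^n\BB$. Taking suprema gives $y\,\tO\approx y$.
\end{proof}

\subsection{The role of contraction}

Call a $\lj$-term \deft{affine} if every variable occurs at most once in the scope of its binder. Contraction never applies to such terms, and for them the incompleteness disappears.

\begin{prop}
If a model equates two closed affine $\lj$-terms $t$ and $u$, then $\unf(t)\eqbe\unf(u)$.
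\end{prop}

\begin{proof}
The unfoldings are affine. A $\beta$-step preserves this property and decreases the size, so both unfoldings have $\beta\eta$-normal forms. If these were distinct, B\"ohm's theorem~\cite[Section 10.4]{Barendregt84} would give combinators $v_1,\ldots,v_n$ with $\unf(t)\,v_1\ldots v_n\eqb\tK$ and $\unf(u)\,v_1\ldots v_n\eqb\tF$. The model would then equate $\tK$ and $\tF$.
\end{proof}

\section{Conclusions}

We have shown that the rules and permutations of $\lj$ are incomplete for every finitary model, and that no effective list of axioms completes them. Reduction keeps the two copies made by a contraction equal, while a finite approximation cannot verify this for infinitely many values. A loop that tests the two copies turns this difference into a least combinator, then into a least fixed point operator, and finally into a $\Pi^0_2$-hard theory.

For arbitrary reflexive cpos we have obtained the same lower bound when the model is sensible or $\bot$ has a name, which rules out $\HH$ and $\HH\eta$. We do not know whether $\lam\beta$ or $\lam\beta\eta$ is the theory of some reflexive cpo. By our results, such a cpo would be neither an FS-domain nor a countably based domain, would lack continuous binary meets, and would have no combinator denoting $\bot$. Continuous L-domains without a countable basis are the natural next case to examine.

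\end{document}
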